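\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\HH}{H}
\title{Smoothing an orbital degeneracy locus:\\ a locally complete family of Kummer fourfolds in $\PP^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Benedetti, Filippini, Manivel and Tanturri gave locally free resolutions of the degeneracy loci attached to Gorenstein orbit closures. One of these loci is a singular model in $\PP^8$ of a generalized Kummer fourfold. We smooth it and obtain a new locally complete family of hyperk\"ahler manifolds. The general fourfold of Kummer type with a polarization of square two and divisibility one is a degeneracy locus in $\PP^8$, cut out by $36$ explicit quartics which depend on a point of $\PP^4$. The moduli space of these fourfolds is birational to $\PP^4/PSp_4(\FF_3)$, and hence rational. We also show that every hyperk\"ahler fourfold in $\PP^8$ has degree $36$, and that there are none in $\PP^7$.
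\end{abstract}

\section{Introduction}

In \cite{BFMT1,BFMT2}, Benedetti, Filippini, Manivel and Tanturri developed orbital degeneracy loci as a source of varieties with trivial or negative canonical bundle. The hyperk\"ahler manifolds found there are Hilbert squares of K3 surfaces. In \cite{BMT} the same method produced the generalized Kummer fourfold of a genus two Jacobian, as the resolution of a locus $D\subset\PP^8$ defined by a trivector in nine variables. The loci $D$ have three moduli, while polarized fourfolds of Kummer type have four.

Explicit families which reach the full number of moduli, called locally complete, are rare. For manifolds of $K3^{[n]}$ type there are the constructions of \cite{BD,OG06,DV,LLSvS,IKKR}, among a few others. For Kummer type the problem stayed open much longer. O'Grady introduced theta groups to attack it \cite{OG}. Agostini, Beri, Giovenzana and R\'ios Ortiz studied the two models of square two of a Jacobian Kummer fourfold \cite{ABGR}; they also report on a construction by Bayer, Perry, Pertusi and Zhao through moduli of stable objects. The first explicit projective family was found very recently by Giovenzana, Rojas and Song \cite{GRS}. Its members have a polarization of square two and divisibility two, and are components of complete intersections of Heisenberg-invariant cubics in $\PP^8$.

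The main purpose of this paper is to construct a second such family, the one which smooths $D$. It dominates the moduli space $\cM$ of fourfolds of Kummer type with a polarization of square two and divisibility \emph{one}. To a point $p\in\PP^4$ we attach a $36$-dimensional space $K_p\subset\wedge^4\CC^9$, and we let $X_p\subset\PP^8$ be the locus of vectors which divide four independent elements of $K_p$. We prove that for general $p$ this is a smooth hyperk\"ahler fourfold, that the general member of $\cM$ arises in this way, and that the ideal of $X_p$ is generated by $36$ quartics, which we write down (Theorem \ref{main}). These fourfolds lie on no cubic, so the description of \cite{GRS} does not apply to them. To our knowledge, no equations were known for the general member of $\cM$.

We then show that $\cM$ is birational to the weighted projective space $\PP(2,3,5,6,9)$ (Theorem \ref{moduli}); see \cite{BBFW} for uniruledness results on moduli spaces of Kummer type. Finally, $\PP^8$ is the smallest projective space containing a hyperk\"ahler fourfold (Theorem \ref{minimal}).

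As in \cite{GRS}, we specialize to a Jacobian and exploit the Heisenberg group. Our starting point is the resolution of $\cO_D$ given in \cite{BFMT2}, which forces the smoothings of $D$ to have a very short Beilinson resolution. The middle of this resolution is an isotropic subspace of $\wedge^4\CC^9$. The key fact is that, on the Heisenberg-invariant subspaces which occur, isotropy reduces to the Pl\"ucker equations of $\mathrm{Gr}(2,5)$. The use of invariant subspaces of an exterior power goes back to Horrocks and Mumford \cite{HM}, and the isotropic shape of Gorenstein resolutions in codimension four was studied by Reid \cite{Reid}. No computer calculation is needed.

The paper is organized as follows. In Section \ref{loci} we classify the isotropic subspaces, define the loci $X_p$ and state the main theorem. In Section \ref{resolutions} we deform $D$ and resolve the structure sheaves of its smoothings. The quartics are computed in Section \ref{quartics}. Section \ref{family} concludes the proof and gives the applications.

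\section{Degeneracy loci of four-forms}\label{loci}

In this section we construct the loci $X_p$. We work over $\CC$. A fourfold is of \emph{Kummer type} if it is a hyperk\"ahler deformation of the generalized Kummer fourfold $\Kum^2(A)$ of an abelian surface. The square $q(L)$ and the divisibility of a line bundle refer to the Beauville--Bogomolov form. One has
\begin{equation}\label{RR}
L^4=9q(L)^2,\qquad \chi(L)=3\binom{q(L)/2+2}{2},
\end{equation}
see \cite{Nieper}. The moduli space $\cM$ is quasi-projective of dimension four, and irreducible by \cite{Onorati}.

\subsection{A reminder on the Heisenberg group}

Let $F=\FF_3^2$. Its four lines through the origin are spanned by
\[
a_1=(1,0),\qquad a_2=(0,1),\qquad a_3=(1,1),\qquad a_4=(1,-1).
\]
Let $V$ be a vector space with basis $(e_b)_{b\in F}$ and coordinates $x_b$. The Heisenberg group $H\subset SL(V)$ is generated by the translations $t_c:e_b\mapsto e_{b+c}$ and the diagonal operators $e_b\mapsto\gamma(b)e_b$, for $\gamma$ a character of $F$. Let $\iota$ be the involution $e_b\mapsto e_{-b}$, and let $G=H\rtimes\langle\iota\rangle\subset SL(V)$. The images of $H$ and $G$ in $PGL(V)$ are $\bar H\simeq(\ZZ/3)^4$ and a group $\bar G$ of order $162$. We write $x^c=t_{-c}x$, so that $(x^c)_b=x_{b+c}$.

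The diagonal operators split $\wedge^4V$ into nine eigenspaces $E_c$, where $E_c$ is spanned by the products $e_{b_1}\wedge\dots\wedge e_{b_4}$ with $\sum b_i=c$. We have $t_cE_0=E_c$ and $\iota E_c=E_{-c}$. So the $H$-submodules of $\wedge^4V$ are the spaces $K=\bigoplus_c t_cK_0$ with $K_0\subset E_0$. If $K$ is stable under $\iota$, then $\iota$ has the same trace on $K$ and on $K_0$.

There are fourteen four-element subsets of $F$ with sum zero: the six sets $\{\pm a_i,\pm a_j\}$, and the eight unions of $\{0\}$ with an affine line not containing $0$. Put
\[
\xi_i=e_{a_i}\wedge e_{-a_i},\qquad
\mu_i=(1+\iota)(e_b\wedge e_{b+a_i}\wedge e_{b-a_i})\quad\text{where }\det(a_i,b)=1.
\]
The trivector $\mu_i$ does not depend on the choice of $b$. Regard $\epsilon_{ij}=\det(a_i,a_j)=\pm1$ as an integer, and let $W$ be a vector space with basis $w_0,\dots,w_4$. The formulas
\[
\theta(w_0\wedge w_i)=e_0\wedge\mu_i,\qquad
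\theta(w_i\wedge w_j)=\epsilon_{ij}\,\xi_i\wedge\xi_j\qquad(1\le i\ne j\le4)
\]
define an isomorphism $\theta$ from $\wedge^2W$ to the $\iota$-invariant part of $E_0$. They are unchanged if some $a_i$ is replaced by $-a_i$. Hence $\theta$ is equivariant for $SL_2(\FF_3)$, which permutes the $e_b$ evenly, and permutes $w_1,\dots,w_4$ through the alternating group $\mathfrak A_4$.

The \emph{weight} of a family of points $b_1,\dots,b_r\in F$, or of the corresponding monomial, is $\sum b_i^2\in\Sym^2F$. Set $\varpi_i=a_i^2$. Up to a scalar, the only linear relation between the $\varpi_i$ is $\sum\varpi_i=0$. Translating a four-element family with sum zero by $c$ adds $c^2$ to its weight.

\subsection{Isotropic subspaces}

\begin{lemma}\label{plucker}
Let $\alpha,\beta\in\wedge^2W$. Then $\theta(\alpha)\wedge t_c\theta(\beta)=0$ for all $c\in F$ if and only if $\alpha\wedge\beta=0$ in $\wedge^4W$.
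\end{lemma}

\begin{proof}
Considering the sum of the indices, we see that $\theta(\alpha)\wedge t_c\theta(\beta)$ is a multiple of the product of the $e_b$ with $b\neq-c$. Fix a generator $\mathrm{vol}$ of $\wedge^9V$ and write
\[
\theta(\alpha)\wedge t_c\theta(\beta)\wedge e_{-c}=B_c(\alpha,\beta)\,\mathrm{vol}.
\]
Applying $t_{-c}$ and then $\iota$ shows that $B_c$ is symmetric. Moreover $B_{gc}(g\alpha,g\beta)=B_c(\alpha,\beta)$ for $g\in SL_2(\FF_3)$.

On basis vectors, $B_0$ is non-zero exactly on the pairs $(w_i\wedge w_j,w_k\wedge w_l)$ with $\{i,j,k,l\}=\{1,2,3,4\}$. By $\mathfrak A_4$-invariance, $B_0(\alpha,\beta)$ is a non-zero multiple of the coefficient of $w_1\wedge w_2\wedge w_3\wedge w_4$ in $\alpha\wedge\beta$.

Now take $c=a_1$. The weights of $\theta(w_0\wedge w_i)$, of $\theta(w_i\wedge w_j)$ and of $F\setminus\{-c\}$ are $-\varpi_i$, $-\varpi_i-\varpi_j$ and $-\varpi_1$. Suppose that $B_{a_1}$ is non-zero on a pair of basis vectors in which $w_i$ occurs $n_i$ times. Comparing weights gives $\varpi_1+\sum_{i\geq1} n_i\varpi_i=0$, so $(n_1,\dots,n_4)$ is $(2,0,0,0)$ or $(0,1,1,1)$.

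In the first case both vectors are $w_0\wedge w_1$, and the product vanishes because $t_{a_1}\mu_1=\mu_1$ and $\mu_1\wedge\mu_1=0$. For the second case, note that $F\setminus\{-a_1\}$ is the disjoint union of $a_1+\{\pm a_3,\pm a_4\}$, the origin and the line $a_1+\FF_3a_2$. So $B_{a_1}(w_0\wedge w_2,w_3\wedge w_4)\ne0$. The stabilizer of $a_1$ permutes $w_2,w_3,w_4$ cyclically. Hence $B_{a_1}(\alpha,\beta)$ is a non-zero multiple of the coefficient of $w_0\wedge w_2\wedge w_3\wedge w_4$ in $\alpha\wedge\beta$. We conclude because $SL_2(\FF_3)$ is transitive on $F\setminus\{0\}$.
\end{proof}

For $p=\sum p_iw_i\neq0$, define the $36$-dimensional $G$-module
\[
K_p=\bigoplus_{c\in F}t_c\,\theta(p\wedge W)\ \subset\ \wedge^4V.
\]
The map $p\mapsto K_p$ embeds $\PP(W)$ in a Grassmannian.

\begin{proposition}\label{isotropic}
Let $K,K'\subset\wedge^4V$ be $G$-submodules of dimension $36$, on each of which $\iota$ has trace $4$. Then $K\wedge K'=0$ in $\wedge^8V$ if and only if $K=K'=K_p$ for some $p\in\PP(W)$.
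\end{proposition}

\begin{proof}
The spaces $K_0$ and $K'_0$ have dimension four, so $\iota$ is the identity on them. Write $K_0=\theta(M)$ and $K_0'=\theta(M')$. By Lemma \ref{plucker}, $K\wedge K'=0$ is equivalent to $M\wedge M'=0$. This holds if $M=M'=p\wedge W$.

Conversely, assume $M\wedge M'=0$. Suppose that some $\alpha\in M$ has rank four, with support $U\subset W$. The equation $\alpha\wedge\beta=0$ forces $\beta\in\wedge^2U$, so $M'\subset\wedge^2U$. Linear spaces of decomposable vectors in $\wedge^2U$ have dimension at most three. So $M'$ also contains an element with support $U$, and $M\subset\wedge^2U$. This is impossible, as the wedge product is non-degenerate on the six-dimensional space $\wedge^2U$.

Thus $\PP(M)$, and likewise $\PP(M')$, is a $\PP^3$ in $\mathrm{Gr}(2,W)$. This means that $M=p\wedge W$ and $M'=p'\wedge W$, and $M\wedge M'=0$ gives $p\wedge p'=0$.
\end{proof}

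\subsection{The loci $X_p$ and their equations}

Let $\PP(V)$ be the space of lines in $V$, with tautological quotient bundle $\cQ$. We identify $\Omega^4=\Omega^4_{\PP(V)}$ with $\wedge^4\cQ(-5)$, so that $\HH^0(\Omega^4(5))=\wedge^4V$. The wedge product is a non-degenerate symmetric form on $\Omega^4$ with values in $\cO(-9)$.

\begin{definition}
Let $\eta_p:K_p\otimes\cO(-5)\to\Omega^4$ be the evaluation map. We denote by $X_p\subset\PP(V)$ the subscheme where $\eta_p$ has rank at most $32$.
\end{definition}

The kernel of $\eta_p$ at $[x]$ consists of the forms $k\in K_p$ with $x\wedge k=0$.

To write equations, let $\pi_i=x_{a_i}x_{-a_i}$. For each of the two affine lines parallel to $a_i$ and not containing $0$, take the product of the three corresponding coordinates, and let $\lambda_i$ be the sum of these two products. For $1\le i\neq j\le4$ set
\begin{gather*}
\varphi_i=x_0(\lambda_i-x_0\pi_i),\qquad
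\psi_i=x_0\Big(\sum_{b\in F}x_b^3-2(x_0^3+x_{a_i}^3+x_{-a_i}^3)\Big),\\
\sigma_{ij}=\sum_{a=\pm a_i}x_a^2\,x_{-a+a_j}\,x_{-a-a_j}.
\end{gather*}
With $\{i,j,k,l\}=\{1,2,3,4\}$ in each term, define five quartics in $x$:
\begin{equation}\label{f}
\begin{aligned}
f_0&=\sum_{i=1}^4 p_i^2\varphi_i+2\sum_{i<j}p_ip_j\,\pi_k\pi_l,\\
f_i&=2p_0^2\varphi_i+p_0p_i\psi_i+2\sum_{j\ne i}\big(p_0p_j\sigma_{ji}+p_j^2\pi_i\pi_j+p_ip_j\pi_j^2+p_kp_l\sigma_{ij}\big).
\end{aligned}
\end{equation}
Let $f=\sum_{i=0}^4f_iw_i$, and let $\kappa_p:V\to K_p$ be the $G$-equivariant quartic map
\[
\kappa_p(x)=\sum_{c\in F}t_c\,\theta\big(p\wedge f(x^c)\big).
\]

\begin{theorem}\label{main}
There is a dense Zariski open subset $U\subset\PP(W)$ such that, for $p\in U$:
\begin{enumerate}
\item $X_p$ is a smooth hyperk\"ahler fourfold of Kummer type and of degree $36$, and $\cO_{X_p}(1)$ has square two and divisibility one;
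\item $X_p$ is projectively normal, and its homogeneous ideal is generated by the $36$-dimensional space of quartics spanned by
\[
p_if_j(x^c)-p_jf_i(x^c),\qquad 0\le i<j\le4,\quad c\in F;
\]
\item for $\kappa=\kappa_p$, the following complex is a resolution of $\cO_{X_p}$:
\begin{equation}\label{res}
0\to\cO(-9)\xrightarrow{\kappa}K_p\otimes\cO(-5)\xrightarrow{\eta_p}\Omega^4\xrightarrow{\eta_p^t}K_p^*\otimes\cO(-4)\xrightarrow{\kappa^t}\cO .
\end{equation}
\end{enumerate}
The classifying map $U\to\cM$ is dominant, so the family is locally complete.
\end{theorem}

The proof is completed in Section \ref{proofmain}.

\section{Locally free resolutions of Kummer fourfolds}\label{resolutions}

In this section we show that the members of an open subset of $\cM$ have a resolution of the form \eqref{res}.

\subsection{The orbital degeneracy locus of a trivector}

A trivector $\omega\in\wedge^3V$ defines a section of $\wedge^3\cQ$. Let $D\subset\PP(V)$ be the locus where this section lies in the codimension four orbit closure $Y_4\subset\wedge^3\CC^8$. We use the following known result. It rests on the resolution of $Y_4$ computed by Kra\'skiewicz and Weyman.

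\begin{theorem}[{\cite[Theorem 2.5 and \S4.9]{BFMT2}, \cite[\S3.1 and \S5]{BMT}}]\label{known}
For general $\omega$, the scheme $D$ is normal and isomorphic to the zero fibre of the sum map $A^{(3)}\to A$, for some abelian surface $A$. Its structure sheaf has the resolution
\[
0\to\cO(-9)\to\Sym^2\cQ^*(-5)\to\Omega^4\to\Sym^2\cQ(-4)\to\cO.
\]
\end{theorem}

\begin{lemma}\label{normalD}
The restriction map $\Sym^kV^*\to\HH^0(\cO_D(k))$ is surjective for all $k\geq 0$, and bijective for $k\le3$.
\end{lemma}

\begin{proof}
Call $F_4\to\dots\to F_1\to\cO$ this resolution. It suffices to check that $\HH^i(F_i(k))=0$ for all $k$, and that $\HH^{i-1}(F_i(k))=0$ for $k\le3$, where $1\le i\le 4$. For $F_2$ and $F_4$ this is Bott's formula. For $F_1$ and $F_3$ it follows from the exact sequence
\[
0\to V\otimes\cO(-1)\to\Sym^2V\otimes\cO\to\Sym^2\cQ\to0
\]
and its dual.
\end{proof}

\subsection{Smoothings}

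\begin{proposition}\label{smoothing}
There is a non-empty Euclidean open subset $\cM^\circ\subset\cM$ such that, for $(X,L)\in\cM^\circ$, the system $|L|$ embeds $X$ in $\PP(V)$ with the following properties:
\begin{enumerate}
\item $X$ is $G$-stable, and $G$ acts trivially on $\HH^2(X,\CC)$;
\item $\Sym^kV^*\to\HH^0(\cO_X(k))$ is surjective for all $k\ge0$, and bijective for $k\le3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_0=\Kum^2(A)$, and let $L_0$ be the pull-back of $\cO_D(1)$ by the Hilbert--Chow morphism $X_0\to D$. It is globally generated and big. Since $D$ is normal, $\HH^0(L_0^k)=\HH^0(\cO_D(k))$. By Lemma \ref{normalD}, Kawamata--Viehweg vanishing and \eqref{RR}, we have $q(L_0)=2$. As $L_0$ is trivial on the contracted curves, it is induced by a class $\Theta$ on $A$, which is a principal polarization. The lattice $\HH^2(A,\ZZ)$ is unimodular, so $L_0$ has divisibility one.

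Represent $\Theta$ by a symmetric divisor. The morphism
\[
X_0\to|3\Theta|,\qquad \{a,b,c\}\mapsto(\Theta+a)+(\Theta+b)+(\Theta+c)
\]
is defined by sections of $L_0$ and is equivariant for $A[3]\rtimes\{\pm1\}$. In suitable coordinates this group acts on $|3\Theta|\simeq\PP(V)$ as $\bar G$ \cite[Chapter 6]{BL}. Since $V$ is irreducible and $h^0(L_0)=9$, the morphism is given by the complete system $|L_0|$; see also \cite[Theorem A]{ABGR}.

Let $(X_s,L_s)_{s\in S}$ be the universal deformation of $(X_0,L_0)$. Its base is smooth of dimension four. The positive powers of $L_0$ have no higher cohomology, so we may shrink $S$ to achieve the following for all $s$. The bundle $L_s$ is globally generated, and
\[
\Sym^k\HH^0(L_s)\to\HH^0(L_s^k)
\]
is bijective for $k\le3$ and surjective for $k=4,5$.

The group $A[3]\rtimes\{\pm1\}$ acts trivially on $\HH^2(X_0,\CC)$. So its action extends to all the fibres \cite[Theorem 2.1]{HT} and preserves $L_s$. Projective representations of a finite group are rigid, so the group still acts as $\bar G$ on $\PP(\HH^0(L_s)^*)$.

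The set of $s$ for which $L_s$ is ample is open. It is non-empty, since it contains the points where $X_s$ has Picard number one. Let $\cM^\circ$ be a non-empty open subset of its image in $\cM$. For such $s$, Kodaira vanishing shows that $\cO_{X_s}$ is $5$-regular with respect to $L_s$. Hence $\HH^0(L_s^k)\otimes\HH^0(L_s)\to\HH^0(L_s^{k+1})$ is surjective for $k\ge5$ \cite[Theorem 1.8.5]{Laz}. The section ring of $L_s$ is thus generated in degree one, and $L_s$ is very ample.
\end{proof}

\subsection{A self-dual resolution}

\begin{proposition}\label{beilinson}
Let $X\subset\PP(V)$ be as in Proposition \ref{smoothing}. There exist $p\in\PP(W)$ and a $G$-equivariant quartic map $\kappa:V\to K_p$ such that \eqref{res} is a resolution of $\cO_X$.
\end{proposition}

\begin{proof}
Let $K=\HH^0(\cI_X(4))^*$. By \eqref{RR} its dimension is $495-459=36$.

The group $G$ acts trivially on $\HH^2(\cO_X)$, and hence on $\HH^4(\cO_X)$. By Serre duality, $\Ext^3(\cI_X,\cO(-9))=\HH^4(\cO_X)^*$ is spanned by an invariant class. This class gives a triangle of $G$-equivariant complexes
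\[
\cO(-9)[2]\to C\to\cI_X\to\cO(-9)[3].
\]
Let $|k|\le4$. The connecting map
\[
\HH^5(\cI_X(k))=\HH^4(\cO_X(k))\to\HH^8(\cO(k-9))
\]
is the transpose of the restriction $\HH^0(\cO(-k))\to\HH^0(\cO_X(-k))$. It is therefore bijective for $k\ge-3$, and injective with cokernel $K$ for $k=-4$. The groups $\HH^i(\cO_X(k))$ vanish for $1\le i\le3$, except for $\HH^2(\cO_X)=\CC$. So the only non-zero hypercohomology groups of the $C(k)$ with $|k|\le 4$ are
\[
\mathbb H^0(C(4))=K^*,\qquad\mathbb H^3(C)=\CC,\qquad\mathbb H^6(C(-4))=K.
\]

Beilinson's spectral sequence \cite{Bei}
\[
E_1^{m,n}=\mathbb H^n(C(4+m))\otimes\Omega^{-m}(-m),\qquad-8\le m\le0,
\]
converges to the cohomology sheaves of $C(4)$. These are $\cO(-5)$ in degree $-2$ and $\cI_X(4)$ in degree $0$. The non-zero terms lie at $(-8,6)$, $(-4,3)$ and $(0,0)$, so only $d_4$ can be non-zero. We obtain a $G$-equivariant exact sequence
\begin{equation}\label{bei}
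0\to\cO(-9)\to K\otimes\cO(-5)\xrightarrow{\alpha}\Omega^4\xrightarrow{\beta}K^*\otimes\cO(-4)\to\cO\to\cO_X\to0 .
\end{equation}

Let $\tau$ be the trace of $\iota$ on $K$. The $+1$ eigenspace of $\iota$ in $V$ has dimension five. Since $X\ne\PP^4$, it contains a vector $x\neq0$ with $[x]\notin X$. On $V/\CC x$ the eigenvalues $1$ and $-1$ both have multiplicity four. So the trace of $\iota$ on the fibre of $\Omega^4$ at $[x]$ is $6$, the coefficient of $t^4$ in $(1-t^2)^4$. The fibre of \eqref{bei} at $[x]$ is exact, so $1-\tau+6-\tau+1=0$ and $\tau=4$.

The maps $\alpha$ and $\beta^t$ are given by two $G$-linear maps $K\to\wedge^4V$. The first is injective because $\HH^0(\cO(-4))=0$. The second is injective because $\Hom(\cI_X,\cO(-4))=0$. The relation $\beta\alpha=0$ says that $\alpha(k)\wedge\beta^t(k')\wedge x=0$ for all $k,k'\in K$ and $x\in V$. That is, $\alpha(K)\wedge\beta^t(K)=0$. By Proposition \ref{isotropic}, both images equal some $K_p$. We may therefore identify $\alpha$ with $\eta_p$ and $\beta$ with $\eta_p^t$.

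Call $\kappa$ the first map of \eqref{bei}. Applying $\mathcal{H}om(-,\cO(-9))$ to the resolution gives a resolution of $\omega_X$ with the same two middle maps. So the transpose of $K_p^*\otimes\cO(-4)\to\cO$ generates the kernel of $\eta_p$, and is a multiple of $\kappa$.
\end{proof}

\begin{lemma}\label{conseq}
Suppose that \eqref{res} resolves $\cO_Y$, for a smooth fourfold $Y\subset\PP(V)$. Then $Y=X_p$ as schemes, and $Y$ is projectively normal. The $36$ coefficients of $\kappa$ are linearly independent and generate the homogeneous ideal of $Y$. Moreover $Y$ determines $p$.
\end{lemma}

\begin{proof}
The cokernel of $\eta_p^t$ is $\cI_Y$, so $X_p$ is defined by the Fitting ideal $\mathrm{Fitt}_3(\cI_Y)$. Outside $Y$ this is the unit ideal. Near a point of $Y$, the ideal $\cI_Y$ is generated by a regular sequence of length four. The entries of its Koszul presentation generate $\cI_Y$, so $\mathrm{Fitt}_3(\cI_Y)=\cI_Y$.

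Projective normality and the statement on the coefficients of $\kappa$ follow from \eqref{res}, since $\HH^1(\Omega^4(k))=\HH^2(\Omega^4(k))=0$ for all $k$ and $\HH^0(\Omega^4(4))=0$.

The kernel $Z$ of $\HH^0(\cI_Y(4))\otimes\cO(-4)\to\cI_Y$ depends only on $Y$. We have
\[
\Ext^i(\Omega^4,\cO(-5))=\HH^i(\Omega^4(4))=0,\qquad \Ext^i(\Omega^4,\cO(-9))=\HH^i(\Omega^4),
\]
and the last group vanishes for $i\ne4$. Hence $\Hom(\Omega^4,Z)=\CC$. So $Y$ determines the map $\Omega^4\to\HH^0(\cI_Y(4))\otimes\cO(-4)$ up to a scalar, and with it the image $K_p$ of $\HH^0(\cI_Y(4))^*\to\wedge^4V$.
\end{proof}

\section{Computing the quartics}\label{quartics}

In this section we identify the map $\kappa$ of Proposition \ref{beilinson}.

\begin{proposition}\label{kernel}
There is a dense Zariski open subset $U_0\subset\PP(W)$ with the following property. For $p\in U_0$ the map $\kappa_p$ is non-zero, and every $G$-equivariant quartic map $\kappa:V\to K_p$ with $x\wedge\kappa(x)=0$ is a multiple of $\kappa_p$.
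\end{proposition}

We extract a linear system from the condition $x\wedge\kappa(x)=0$. We then check that \eqref{f} solves it, and that the solution is unique for one value of $p$.

\subsection{A linear system}

Let $\mathcal S$ be the space of $\iota$-invariant quartics which involve only monomials $x_{b_1}\cdots x_{b_4}$ with $\sum b_i=0$. It has dimension $35$, and the following basis.
\[
\begin{array}{c|c|c|c|c|c}
\text{weight}&0&-\varpi_i&\varpi_i&-\varpi_i-\varpi_j&\varpi_i-\varpi_j\\ \hline
\text{basis}&x_0^4,\ x_0(x_{a_i}^3+x_{-a_i}^3)&x_0^2\pi_i,\ \varphi_i&\pi_i^2&\pi_i\pi_j&\sigma_{ij}
\end{array}
\]
The $27$ weights in this table are distinct.

An equivariant quartic map $V\to K_p$ has the form
\[
\kappa(x)=\sum_ct_c\,\theta(P(x^c)),\qquad P=\sum_{i<j}P_{ij}\,w_i\wedge w_j\in(p\wedge W)\otimes\mathcal S.
\]
Set $P_{ji}=-P_{ij}$, and for $g\in\mathcal S$ define
\[
(T_ig)(x)=x_{-a_i}\,g(x^{a_i})+x_{a_i}\,g(x^{-a_i}).
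\]

Let us compute the coefficient of $e_0\wedge\xi_i\wedge\xi_j$ in $x\wedge\kappa(x)$. The form $\theta(w_i\wedge w_j)$ contributes $\epsilon_{ij}x_0P_{ij}(x)$. The form $t_{-a_i}\theta(w_0\wedge w_j)$ contains the term $-\epsilon_{ij}\,e_{-a_i}\wedge e_0\wedge\xi_j$, so it contributes $-\epsilon_{ij}x_{a_i}P_{0j}(x^{-a_i})$. The three remaining contributions are obtained from this one by applying $\iota$ and by exchanging $i$ and $j$. Thus $x\wedge\kappa(x)=0$ implies
\begin{equation}\label{system}
x_0P_{ij}=T_iP_{0j}-T_jP_{0i}\qquad(1\le i\ne j\le4).
\end{equation}

Write $o=x_0$. Write $u,v,y,z$ for $x_{a_1},\dots,x_{a_4}$, and $u',v',y',z'$ for the opposite coordinates. Put $[g]=g+\iota g$. Then
\[
\lambda_1=[vyz'],\quad\lambda_2=[uyz],\quad\lambda_3=[u'vz],\quad\lambda_4=[u'v'y].
\]
The operator $T=T_1$ is $g\mapsto[u'g(x^{a_1})]$, and $x\mapsto x^{a_1}$ is the substitution
\[
o\to u\to u'\to o,\qquad v\to y\to z'\to v,\qquad v'\to z\to y'\to v'.
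\]
For $\{j,k,l\}=\{2,3,4\}$, this gives
\begin{equation}\label{values}
\begin{aligned}
T\varphi_1&=2\pi_1(\lambda_1-o\pi_1), & T\varphi_j&=2o\pi_1\pi_j,\\
T(o^2\pi_1)&=2o\pi_1^2, & T(o^2\pi_j)&=\pi_1\lambda_j,\\
T(o^4)&=\pi_1[u^3], & T(o[u^3])&=\pi_1([u^3]+2o^3),\\
T(o[x_{a_j}^3])&=\pi_1([x_{a_k}^3]+[x_{a_l}^3]), & T\psi_2&=2\pi_1(o^3+[v^3]),\\
T(\pi_1^2)&=o^2[u^3], & T(\pi_2^2)&=[u'y^2z^2],\\
T(\pi_3^2)&=[u'v'^2z'^2], & T(\pi_4^2)&=[u'v^2y'^2],\\
T(\pi_1\pi_j)&=o\sigma_{1j}, & T(\pi_k\pi_l)&=\pi_j\lambda_j,\\
T\sigma_{1j}&=\pi_j[u^3]+o^2\lambda_j, & T\sigma_{j1}&=\pi_k\lambda_l+\pi_l\lambda_k,\\
T\sigma_{32}&=o[u'vz'^2]+[u^2v^2y], & T\sigma_{42}&=o[uvy^2]+[u^2v'^2z],\\
T\sigma_{23}&=o\sigma_{42}+[u'^2vy^2], & T\sigma_{24}&=o\sigma_{32}+[u'^2v'z^2].
\end{aligned}
\end{equation}
The values on $\sigma_{34}$ and $\sigma_{43}$ follow by symmetry.

\subsection{Its solution}

\begin{lemma}\label{exists}
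For every $p$, the element $P=p\wedge f$ satisfies \eqref{system}.
\end{lemma}

\begin{proof}
Both \eqref{f} and \eqref{system} are symmetric under $GL_2(\FF_3)$, which acts on the indices $1,\dots,4$ through $\mathfrak S_4$. So we may take $(i,j)=(1,2)$. Let $\rho$ be the reflection exchanging $a_1$ and $a_2$. It acts by $u\leftrightarrow v$, $u'\leftrightarrow v'$, $z\leftrightarrow z'$ and $p_1\leftrightarrow p_2$, and fixes the other variables. Equation \eqref{system} says that
\[
R=p_0Tf_2-p_2Tf_0-o\,p_1f_2
\]
is invariant under $\rho$.

By \eqref{values}, the non-zero coefficients of $R/2$, as a cubic in $p$, are the following. Here $\{k,l\}=\{3,4\}$.
\[
\begin{array}{ll|ll}
\toprule
p_0^2p_1&\pi_2(o^3+[u^3])&p_0^2p_2&\pi_1(o^3+[v^3])\\
p_0p_1p_3&[u'^2v'z^2]&p_0p_2p_3&[u'v'^2z'^2]\\
p_0p_1p_4&[u'^2vy^2]&p_0p_2p_4&[u'v^2y'^2]\\
p_1^3&-o\pi_1\pi_2&p_2^3&-o\pi_1\pi_2\\
p_1^2p_2&-\pi_1\lambda_1&p_1p_2^2&-\pi_2\lambda_2\\
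p_1^2p_k&-o\sigma_{2l}&p_2^2p_k&-o\sigma_{1l}\\
p_1p_k^2&-o\pi_2\pi_k&p_2p_k^2&-o\pi_1\pi_k\\
p_1p_3p_4&-o\sigma_{21}&p_2p_3p_4&-o\sigma_{12}\\
\midrule
p_0^3&2o\pi_1\pi_2&p_0p_1p_2&\frac12o^2(o^3+[u^3+v^3-y^3-z^3])\\
p_0^2p_3&o[u'vz'^2]+[u^2v^2y]&p_0^2p_4&o[uvy^2]+[u^2v'^2z]\\
p_0p_k^2&\pi_l\lambda_l&p_0p_3p_4&\pi_3\lambda_4+\pi_4\lambda_3\\
p_1p_2p_k&-\pi_k\lambda_k-o\pi_k^2&&\\
\bottomrule
\end{array}
\]
In the upper part, $\rho$ exchanges the two columns. In the lower part it fixes every entry.
\end{proof}

\begin{lemma}\label{unique}
For $p=w_2$, the solutions of \eqref{system} in $(p\wedge W)\otimes\mathcal S$ form a line, spanned by $p\wedge f$.
\end{lemma}

\begin{proof}
Here $P_{0i}=0$ for $i\ne2$. With $g=P_{02}$, the system gives $x_0P_{i2}=T_ig$ for $i=1,3,4$. So $g$ determines $P$, and $T_ig\equiv0$ modulo $x_0$ for these three values of $i$.

The operator $T_i$ shifts weights by $2\varpi_i$, so its kernel modulo $x_0$ can be computed one weight at a time. By \eqref{values} and symmetry, this kernel is spanned by
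\[
x_0^4-x_0(x_{a_i}^3+x_{-a_i}^3),\qquad x_0^2\pi_i,\qquad\varphi_j\ \ (j\ne i),\qquad\pi_i\pi_j\ \ (1\le j\le4).
\]
The intersection of these kernels for $i=1,3,4$ is $\CC\varphi_2$. Finally $p\wedge f\ne0$, since its coefficient $P_{02}$ is $-\varphi_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
The solution spaces of \eqref{system} are the fibrewise kernels of a morphism of vector bundles on $\PP(W)$. By Lemma \ref{unique} and semicontinuity, they have dimension at most one, and $p\wedge f\neq0$, on a neighbourhood $U_0$ of $w_2$. By Lemma \ref{exists} they are spanned there by $p\wedge f$.
\end{proof}

\section{The family and its moduli}\label{family}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

Let $\Pi\subset\PP(W)$ be the set of points $p$ obtained from members of $\cM^\circ$ by Proposition \ref{beilinson}. By Lemma \ref{conseq}, every member of $\cM^\circ$ is isomorphic to $X_p$ for some $p\in\Pi$.

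Let $Z\subsetneq\PP(W)$ be a closed subset. We claim that the members of $\cM$ of the form $X_p$ with $p\in Z$ lie in a subvariety of dimension at most three. Indeed, the $X_p$ form an algebraic family. We can partition $Z$ into finitely many connected locally closed subvarieties, over each of which the family is flat, and the fibres are either all smooth or all singular. Each stratum containing a member of $\cM$ then maps algebraically to $\cM$, which proves the claim. Since $\cM^\circ$ is open in a four-dimensional variety, $\Pi$ is Zariski dense.

For $p\in\Pi\cap U_0$, the relation $\eta_p\kappa=0$ means that $x\wedge\kappa(x)=0$. By Proposition \ref{kernel} we may take $\kappa=\kappa_p$. By density, \eqref{res} with $\kappa=\kappa_p$ is a complex for every $p$. It depends algebraically on $p$.

At a point of $\Pi\cap U_0$ this complex resolves the structure sheaf of a smooth fourfold. By the local criterion of flatness and the properness of $\PP(V)$, the same holds on a Zariski neighbourhood $U$ of that point, and these fourfolds form a smooth projective family over $U$. Since $U$ is connected, they are all of Kummer type, with a polarization of square two and divisibility one. Their degree is $36$ by \eqref{RR}. Lemma \ref{conseq} identifies them with the $X_p$ and gives (2).

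Finally, apply the claim to $Z=\PP(W)\setminus U$. The image of $U$ in $\cM$ contains $\cM^\circ$ outside a subvariety of dimension at most three, so it is dense.\qed

\subsection{The moduli space}

Let $N$ be the normalizer of $\bar H$ in $PGL(V)$. It is classical that $N/\bar H\simeq Sp_4(\FF_3)$, with $\iota$ mapping to $-1$. So $N$ normalizes $\bar G$, and $\Gamma=N/\bar G$ is the simple group $PSp_4(\FF_3)$.

\begin{theorem}\label{moduli}
The group $\Gamma$ acts on $\PP(W)$, and for $p,p'\in U$ the polarized manifolds $X_p$ and $X_{p'}$ are isomorphic if and only if $p'\in\Gamma p$. The moduli space $\cM$ is birational to
\[
\PP(W)/\Gamma\simeq\PP(2,3,5,6,9).
\]
In particular it is rational.
\end{theorem}

\begin{proof}
Let $g\in GL(V)$ lift an element of $N$. All the elements of $\bar H\iota$ are conjugate to $\iota$ under $\bar H$. So $g^{-1}\iota g$ is a scalar multiple of an $H$-conjugate of $\iota$, and the scalar is $1$ because $\iota$ has trace $1$. Hence $gK_p$ is an isotropic $G$-module on which $\iota$ has trace $4$. By Proposition \ref{isotropic} it equals $K_{g\cdot p}$ for a unique point $g\cdot p$. This defines an action of $\Gamma$ on $\PP(W)$ by automorphisms, and $gX_p=X_{g\cdot p}$.

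Conversely, an isomorphism $X_p\simeq X_{p'}$ of polarized manifolds is induced by some $g\in PGL(V)$. On a fourfold of Kummer type, the automorphisms acting trivially on $\HH^2$ form a group of order $162$, by \cite{BNS} and \cite[Theorem 2.1]{HT}. The group $\bar G$ acts faithfully on every $X_p$ with $p\in U$. It acts trivially on $\HH^2$, since it does so for one $p$. It is therefore the whole of this group, and $g$ normalizes $\bar G$ and its unique Sylow $3$-subgroup $\bar H$. Thus $g\in N$ and $X_{g\cdot p}=X_{p'}$. By Lemma \ref{conseq}, $p'=g\cdot p$. So the dominant rational map $\PP(W)/\Gamma\dashrightarrow\cM$ is generically injective, hence birational.

The action of $\Gamma$ is non-trivial, as $SL_2(\FF_3)$ permutes $w_1,\dots,w_4$ non-trivially. It lifts to a linear action on $W$, because the Schur multiplier of $\Gamma$ has order two, which is prime to five. The only non-trivial representations of $\Gamma$ of dimension at most five are the Burkhardt representation and its conjugate \cite{Atlas}. In either of them $\Gamma\times\{\pm1\}$ is the complex reflection group $G_{33}$, whose invariants form a polynomial ring with generators of degrees $4,6,10,12,18$ \cite{ST}. This identifies the quotient.
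\end{proof}

\subsection{Hyperk\"ahler fourfolds in $\PP^8$}

Abelian surfaces in $\PP^4$ have degree ten by the self-intersection formula. Here is the analogous statement for hyperk\"ahler fourfolds.

\begin{theorem}\label{minimal}
Let $X\subset\PP^8$ be a smooth hyperk\"ahler fourfold, of any deformation type. Then $X$ has degree $36$ and Euler characteristic $108$, and it lies in no hyperplane.
\end{theorem}

\begin{proof}
Let $h$ be the hyperplane class, and put $d=\int h^4$, $s=\int c_2h^2$ and $e=\int c_4$. We use three standard facts.

First, $\chi(\cO_X)=3$ gives $\int c_2^2=720+e/3$.

Second, by \cite{Nieper}, $\int\exp(th)\sqrt{\mathrm{td}}=(1+\lambda t^2)^2\int\sqrt{\mathrm{td}}$ for some constant $\lambda$. Hence
\[
s^2=384\,d\int\sqrt{\mathrm{td}}=d\,(336-e/9).
\]

Third, $b_4=46+10b_2-b_3$ and $b_4\ge b_2(b_2+1)/2$, see \cite{Guan}. Since $e=48+12b_2-3b_3$ and $b_3\geq0$, these imply $-135\le e\le324$.

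The self-intersection formula for $X\subset\PP^8$ reads $d^2=126d-36s+\int c_2^2-e$. Eliminating $\int c_2^2$ and $e$, we get
\[
d\,(d-36)^2=6\,(s-3d)^2.
\]
If $d\ne36$, then $d=6m^2$ for an integer $m$, and $s=6mk$ with $k=3m\pm(m^2-6)$. So $e=3024-54k^2$. This is at least $378$ if $|k|\le7$, and at most $-432$ if $|k|\ge8$, a contradiction. Hence $d=36$, $s=108$ and $e=108$.

If $X$ were contained in $\PP^7$, its normal bundle there would have rank three. But the fourth Chern class of this bundle would have degree $70d-28s+\int c_2^2-e=144\ne0$.
\end{proof}

Fourfolds of $K3^{[2]}$ type have Euler characteristic $324$. So a fourfold of known deformation type in $\PP^8$ is of Kummer type, with $q(h)=2$ and with divisibility one or two. The general member of the second moduli space is described in \cite{GRS}, and Theorem \ref{main} describes the general member of the first.

\end{document}
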